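\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Maximal expansion rate for Muskat]{The maximal expansion rate of mixing zones for the Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every admissible weak solution of the incompressible porous media equations with Muskat-type initial data remains unmixed outside a neighbourhood of the interface of width $Ct$, where $C$ does not depend on the solution. For the flat unstable interface, the rate $2$ of Otto's relaxation was expected to be the largest possible. We show that it is not: there are solutions which mix throughout $\{|x_2|<ct\}$ with $c>2$. For horizontally periodic solutions the rate $2$ is correct to leading order as $t\to\infty$, and the largest possible excess is exactly of order $\log t$.
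\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$ and the velocity $u$ of a fluid of constant viscosity, driven by gravity through a homogeneous porous medium, obey the incompressible porous media (IPM) equations
\begin{align}
\partial_t\rho+\dv(\rho u)&=0\,,\label{IPM1}\\
\dv u&=0\,,\label{IPM2}\\
u+\nabla p&=-(0,\rho)\,,\label{IPM3}\\
\rho(x,0)&=\rho_0(x)\,.\label{IPM4}
\end{align}
We work in two dimensions with data of Muskat type: two fluids, whose densities we normalize to $\pm1$, lie on the two sides of an interface $\Gamma$. The model case is the flat interface with the heavy fluid on top,
\begin{equation}\label{e:flat}
\rho_0(x)=\sgn x_2\,.
\end{equation}

\subsection*{The Muskat problem}

If the fluids stay separated, \eqref{IPM1}--\eqref{IPM4} is an evolution equation for the interface. It is ill-posed in Sobolev spaces when the heavy fluid is on top \cite{cg}, and in experiments the interface is replaced by a growing \emph{mixing zone}. Otto \cite{otto1} described this zone by relaxing the gradient flow structure of the equations. For the datum \eqref{e:flat} his coarse-grained density is
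\begin{equation}\label{e:otto}
\bar\rho(x,t)=\frac{x_2}{2t}\quad\text{for }|x_2|<2t,\qquad \bar\rho(x,t)=\sgn x_2\quad\text{otherwise,}
\end{equation}
so that the zone expands at rate $2$.

\subsection*{Weak solutions}

We use the following class, which includes solutions with unbounded velocity.

\begin{definition}\label{d:weak}
Let $0<T\le\infty$. A pair $(\rho,u)$ is an \emph{admissible weak solution} on $[0,T)$ if $|\rho|\le1$,
\begin{equation}\label{e:uloc}
\esssup_{t<\tau}\ \sup_{x\in\R^2}\int_{B_1(x)}|u(y,t)|\,dy<\infty\qquad\text{for all }\tau<T,
\end{equation}
and \eqref{IPM1}--\eqref{IPM4} hold in the sense of distributions. It \emph{mixes} in an open set $\Omega\subset\R^2\times(0,T)$ if $|\rho|=1$ a.e.\ and both sets $\{\rho=\pm1\}$ have positive measure in every ball contained in $\Omega$.
\end{definition}

The density determines $u$ only up to a function of time, which corresponds to a translation of the whole solution. Any statement about speeds therefore has to fix a frame.

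\subsection*{Mixing solutions and their expansion rate}

Convex integration was first applied to IPM in \cite{cfg}. Sz\'ekelyhidi \cite{sz} computed the relaxation of the equations and obtained, for the datum \eqref{e:flat} and every $c<2$, solutions which mix in $\{|x_2|<ct\}$. Curved interfaces were treated by Castro, C\'ordoba and Faraco \cite{ccf} and, with piecewise constant subsolutions, by F\"orster and Sz\'ekelyhidi \cite{fs}. There are extensions to variable rates \cite{ns}, to bubbles and turned interfaces \cite{cfm}, to a viscosity jump \cite{me,lm} and to Otto's macroscopic equation \cite{cafg}.

These works construct particular zones, and none of them has a rate above Otto's. Much less is known about the zone of an \emph{arbitrary} solution. It is shown in \cite{sz} that the rate is at most $2$ if the coarse-grained density does not depend on $x_1$. On this basis $2$ is expected in \cite{fs} to be the largest possible rate, and \eqref{e:otto} is regarded as the evolution selected by maximal mixing, see \cite{sz,fs,lm}. Without the symmetry assumption, the estimates in the literature are averaged ones. Otto \cite[Remark 2.1]{otto2} obtains linear growth up to an exceptional set of volume fraction $O(t^{-1/2})$, and Menon and Otto \cite{mo} bound the potential energy in the presence of diffusion. The pointwise bounds in \cite{mo} concern a reduced model in which the vertical velocity is a local function of $\rho$ and its horizontal mean.

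\subsection*{The main results}

Our first result is that all admissible weak solutions have a mixing zone which grows at most linearly. Let $\Gamma\subset\R^2$ be closed, write $\Gamma_r=\{x:\dist(x,\Gamma)<r\}$, and assume that
\begin{equation}\label{e:Gamma}
|\Gamma_r\cap B_R(x)|\le\Lambda\, rR\qquad\text{for all }x\in\R^2,\ 0<r\le R.
\end{equation}
This holds for Lipschitz graphs and for chord-arc curves.

\begin{theorem}\label{t:finite}
Let $\rho_0$ be equal to $1$ or to $-1$ in each component of $\R^2\setminus\Gamma$, and suppose that $u_0\in L^\infty(\R^2)$ satisfies $\dv u_0=0$, $\curl u_0=-\partial_1\rho_0$. Let $(\rho,u)$ be an admissible weak solution on $[0,T)$ with
\begin{equation}\label{e:frame}
\lim_{R\to\infty}\fint_{B_R(0)}\big(u(x,t)-u_0(x)\big)\,dx=0\qquad\text{for a.e. }t.
\end{equation}
Then
$$
\rho(x,t)=\rho_0(x)\qquad\text{a.e.\ in }\ \big\{\dist(x,\Gamma)>C(1+\|u_0\|_{L^\infty})\,t\big\},
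$$
where $C$ depends only on $\Lambda$.
\end{theorem}

The theorem covers the stable and the unstable regime, and in particular the data in \cite{fs}. Its point is that $C$ does not involve $u$: the velocity is a singular integral of a bounded function and obeys no a priori bound in $L^\infty$.

For the datum \eqref{e:flat} we take $u_0=0$. By Theorem \ref{t:finite} there is then a smallest constant $c_*<\infty$ such that all admissible weak solutions satisfying \eqref{e:frame} are unmixed in $\{|x_2|>c_*t\}$. This is the maximal expansion rate. Our second result says that $c_*>2$.

\begin{theorem}\label{t:fast}
There exists $c^\sharp>2$ with the following property. For the datum \eqref{e:flat} there are infinitely many admissible weak solutions on $[0,\infty)$, with bounded velocity satisfying \eqref{e:frame}, which mix in
$$
\{(x,t):\ |x_2|<c^\sharp t\}.
$$
A sequence of them converges weakly* to a density $\bar\rho$ with $\sup|\bar\rho|<1$ on this set.
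\end{theorem}

Thus Otto's mixing zone is not the largest one, and maximal expansion does not select \eqref{e:otto}. The zone in Theorem \ref{t:fast} is wider than Otto's at every time and above every point of the interface, and the additional region carries a fixed volume fraction of both fluids.

These solutions use horizontal length scales proportional to $t$. If the horizontal scale is bounded, the excess is much smaller, and we determine its order.

\begin{theorem}\label{t:channel}
Consider admissible weak solutions which are $2\pi$-periodic in $x_1$ and satisfy $\int_0^{2\pi}u_2\,dx_1=0$.
\begin{enumerate}
\item[(i)] There is a universal constant $C$ such that, whenever $\rho_0=\sgn x_2$ for $|x_2|>h$, every such solution satisfies
$$
\rho(x,t)=\sgn x_2\qquad\text{a.e.\ in }\ \{|x_2|>h+2t+\log(1+t)+C\}.
$$
\item[(ii)] There are $\gamma,t_*>0$ and infinitely many such solutions on $[0,\infty)$, with datum \eqref{e:flat} and bounded velocity, which mix in
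$$
\{(x,t):\ t>t_*,\ |x_2|<2t+\gamma\log t\}.
$$
\end{enumerate}
\end{theorem}

Other periods follow by scaling. In particular the exceptional set, which is empty for $x_1$-independent densities by \cite{sz}, is not empty in general, but it lies in a layer of logarithmic thickness. We do not determine the value of $c_*$ or the best coefficient of $\log t$, and the constants $c^\sharp-2$ and $\gamma$ given by our proofs are small.

The lower bounds have a simple mechanism. A dilute suspension of light fluid can rise at any speed below $2$ \emph{relative to the mean flow}. The mean flow vanishes if the density does not depend on $x_1$, whereas a horizontal modulation creates updrafts and downdrafts. The suspension can stay in the updrafts, because moving sideways with speed $v$ costs only $O(v^2)$ in vertical speed. For the upper bounds we combine De Giorgi's iteration with a commutator estimate, which shows that a small mass cannot accelerate itself by more than a fixed amount. Splitting the velocity into a near and a far field is familiar from the confinement of vorticity for the Euler equations \cite{ma,cd}.

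In Section \ref{s:sub} we recall subsolutions and prove a criterion for constructing them, Theorem \ref{t:crit}. Sections \ref{s:finite} and \ref{s:channel} contain the upper bounds. They are proved for all subsolutions, so they also apply to all weak solutions of the macroscopic equation in \cite{cafg}. The solutions in Theorem \ref{t:fast} and Theorem \ref{t:channel}(ii) are constructed in Sections \ref{s:plane} and \ref{s:jet}.

\section{Subsolutions for the IPM equations}\label{s:sub}

It is convenient to work with the volume fraction $\theta=\frac12(1-\rho)$ of the light fluid and with its flux $F$. Let $e_1,e_2$ be the standard basis and
$$
D=\{w\in\R^2:\ |w-e_2|<1\}.
$$

\begin{definition}\label{d:sub}
A triple $(\theta,u,F)$ is a \emph{subsolution} with datum $\theta_0$ if $0\le\theta\le1$, $u$ satisfies \eqref{e:uloc}, the system
\begin{equation}\label{e:lin}
\partial_t\theta+\dv F=0,\qquad\dv u=0,\qquad\curl u=2\partial_1\theta,\qquad\theta|_{t=0}=\theta_0
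\end{equation}
holds in the sense of distributions, and
\begin{equation}\label{e:hull}
F-\theta u\in\theta(1-\theta)\overline D\qquad\text{a.e.}
\end{equation}
It is \emph{strict} if it is bounded, continuous for $t>0$, and $F-\theta u\in\theta(1-\theta)D$ in its mixing zone $\Omega_{mix}=\{t>0,\ 0<\theta<1\}$.
\end{definition}

With $m=u-2F$, condition \eqref{e:hull} is the inequality $|m-\rho u+\frac12(1-\rho^2)e_2|\le\frac12(1-\rho^2)$ of \cite{sz,fs}. Every admissible weak solution gives a subsolution with $F=\theta u$. In the other direction we have the following known result, see \cite[Section 4]{sz}, \cite{ccf} and \cite[Theorem 2.2]{fs}.

\begin{theorem}\label{t:ci}
Let $(\bar\theta,\bar u,\bar F)$ be a strict subsolution on $[0,\infty)$ with $\Omega_{mix}\neq\emptyset$. Then there are infinitely many admissible weak solutions with datum $1-2\theta_0$ and bounded velocity which mix in $\Omega_{mix}$ and coincide with $(1-2\bar\theta,\bar u)$ outside of it. A sequence of their densities converges weakly* to $1-2\bar\theta$. If the subsolution is periodic in $x_1$, the solutions can be taken periodic.
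\end{theorem}

The references state this for finite time intervals. The construction adds compactly supported solutions of the linear system inside $\Omega_{mix}$, and the resulting bound on $u$ depends only on $\|\bar u\|_{L^\infty}$. It can therefore be carried out separately in each cell of a space-time grid, which gives the global and the periodic statement.

Write $x^*=(x_1,-x_2)$. Subsolutions are preserved by translations, by the scaling $(x,t)\mapsto(\lambda x,\lambda t)$, and by the exchange of the two fluids,
\begin{equation}\label{e:mirror}
(\theta,u,F)(x,t)\ \longmapsto\ \big(1-\theta,\ u^*,\ (u-F)^*\big)(x^*,t).
\end{equation}
We always take $\theta$ to be weakly* continuous in time. Then, for Lipschitz functions $\varphi$ with compact support in $x$,
\begin{equation}\label{e:test}
\frac{d}{dt}\int\theta\varphi\,dx=\int\theta\,\partial_t\varphi+F\cdot\nabla\varphi\,dx,\qquad\text{and}\qquad|F|\le\theta(|u|+2).
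\end{equation}

Let $\sigma=\sum_k\sigma_k(x_2)e^{ikx_1}$ be bounded and $P$-periodic in $x_1$, with $k\in\frac{2\pi}{P}\Z$. The \emph{velocity of $\sigma$} is $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$, where
\begin{equation}\label{e:psi}
\psi=-i\sum_{k\ne0}\sgn k\,\big(e^{-|k||\cdot|}*\sigma_k\big)(x_2)\,e^{ikx_1}.
\end{equation}
It satisfies $\curl u=\Delta\psi=2\partial_1\sigma$. The kernel in \eqref{e:psi} is integrable over one period, so that $|\psi|\le CP\|\sigma\|_{L^\infty}$. If $\sigma$ is Lipschitz, elliptic estimates show that $u$ is H\"older continuous and
\begin{equation}\label{e:ubound}
\|u\|_{L^\infty}\le C\big(\|\sigma\|_{L^\infty}+P\|\nabla\sigma\|_{L^\infty}\big).
\end{equation}

Both of our constructions perturb the flat subsolution of \cite{sz} with rate $c\in[1,2)$,
$$
\theta^c=\max\Big\{0,\min\Big\{1,\ \frac12-\frac{x_2}{2ct}\Big\}\Big\},\qquad F^c=c\,\theta^c(1-\theta^c)e_2 .
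$$
As in \cite{fs}, we do not solve an evolution equation, and errors are absorbed by the strict inequality. We call $(\sigma,G)$ a \emph{perturbation} if
\begin{itemize}
\item $\sigma$ and $G$ are bounded, continuous for $t>0$, and vanish for $|x_2|>3t$;
\item $\partial_t\sigma+\dv G=0$ for $t>0$;
\item $\sigma$ and $G_1$ are odd in $x_2$, and $G_2$ is even;
\item on each compact time interval in $(0,\infty)$, $\sigma$ is Lipschitz and periodic in $x_1$.
\end{itemize}
Its velocity $u$ is then continuous for $t>0$. The following criterion splits $\sigma$ into a part $\sigma'$, which is small compared with $\theta^c$, and a cloud $\sigma''$ which moves with its own velocity $V$.

\begin{theorem}\label{t:crit}
There is a universal $\delta\in(0,\frac1{12})$ with the following property. Let $1\le c<2$ and $\eta=2-c$, and let $(\sigma,G)$ be a perturbation whose velocity satisfies $|u|\le\delta\eta$. Suppose that at each point with $x_2\ge0$, $t>0$ we can write $\sigma=\sigma'+\sigma''$ and $G=G'+\sigma''V$ with
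\begin{gather}
|\sigma'|\le\min\{\tfrac12\theta^c,\delta\eta\},\qquad|G'-c\sigma'e_2|\le\delta\eta\,\theta^c,\label{e:c1}\\
0\le\sigma''\le\delta\eta,\qquad V-u\in(1-\sigma'')D\quad\text{if }\sigma''>0.\label{e:c2}
\end{gather}
Then there is a strict subsolution for the datum \eqref{e:flat} with density $\theta=\theta^c+\sigma$, velocity $u$ and
$$
\Omega_{mix}=\{|x_2|<ct\}\cup\{\sigma\ne0\}.
$$
It is $P$-periodic in $x_1$ if $(\sigma,G)$ is.
\end{theorem}

\begin{proof}
Let $\chi=\chi_0(x_2/t)$, where $\chi_0$ is smooth, $\chi_0(-s)=1-\chi_0(s)$ and $\chi_0(s)=0$ for $s\ge\frac12$. With $\psi$ from \eqref{e:psi}, set
$$
F=F^c+G+\nabla^\perp(\chi\psi).
$$
Since $\psi$ is odd in $x_2$, we have $|\psi|\le\delta\eta|x_2|$. Hence $F$ is bounded, and \eqref{e:lin} holds. The triple $(\theta,u,F)$ is invariant under \eqref{e:mirror}, so it suffices to consider $x_2\ge0$. There
$$
F-\theta u=W+\sigma''(V-u),\qquad W=F^c+G'-\sigma'u+E,
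$$
with $E=(\chi-\theta^c)u+\psi\nabla^\perp\chi$. For $x_2\ge t/2$ we have $E=-\theta^cu$, and for $x_2\le t/2$ we have $\theta^c\ge\frac14$. In both cases $|E|\le C\delta\eta\,\theta^c$.

Put $a=\theta^c+\sigma'$ and $\lambda=a(1-a-2\sigma'')$. Then $0\le\theta<1$, $\lambda\ge\theta^c/8$ and
$$
\theta(1-\theta)=\lambda+\sigma''(1-\sigma'').
$$
Moreover
$$
W-c\lambda e_2=c\big(\sigma'(a+\theta^c)+2a\sigma''\big)e_2+(G'-c\sigma'e_2)-\sigma'u+E,
$$
so that $|W-c\lambda e_2|\le C\delta\eta\,\theta^c$. Since $B_\eta(ce_2)\subset D$, for small $\delta$ we obtain $W\in\lambda D$ where $\theta^c>0$. Where $\theta^c=0$ we have $W=0$ and $\lambda=0$. By \eqref{e:c2} and the convexity of $D$, it follows that $F-\theta u\in\theta(1-\theta)D$ where $\theta^c>0$ or $\sigma''>0$. At all other points $\theta=0$ and $F=0$.
\end{proof}

The solutions which Theorem \ref{t:ci} produces from such a subsolution satisfy \eqref{e:frame} with $u_0=0$, and in the periodic case they have zero vertical flux. Indeed, at each time $\psi$ is bounded, and their velocity is bounded and equal to $\nabla^\perp\psi$ outside a horizontal strip.

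\section{Finite speed of propagation}\label{s:finite}

Let $\cT$ be the Fourier multiplier on $\R^2$ with symbol $2\xi_1\xi^\perp/|\xi|^2$. Then $\dv\cT f=0$, $\curl\cT f=2\partial_1f$ and $\|\cT f\|_{L^2}\le2\|f\|_{L^2}$. Away from the origin the kernel of $\cT$ is bounded by $C|x|^{-2}$. Hence, for Lipschitz $g$ and integrable $f$ with $|f|\le1$,
\begin{equation}\label{e:comm}
|g\,\cT f-\cT(gf)|(x)\le C\|\nabla g\|_{L^\infty}\int\frac{|f(y)|}{|x-y|}\,dy\le C\|\nabla g\|_{L^\infty}\|f\|_{L^1}^{1/2}.
\end{equation}
The main step is a local statement, in which the velocity is controlled only on average.

\begin{lemma}\label{l:local}
There is a universal $\delta_0>0$ with the following property. Let $(\theta,u,F)$ be a subsolution with $\theta_0=0$ in $B_r(x_0)$, and suppose that
$$
\fint_{B_r(x_0)}|u(x,t)|\,dx\le U\quad\text{for a.e. }t<\tau,\qquad\tau\le\frac{\delta_0r}{1+U}\,.
$$
Then $\theta=0$ in $B_{r/8}(x_0)$ for $t\le\tau$.
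\end{lemma}

\begin{proof}
We may assume $x_0=0$ and $r=1$. Let $K>0$ be a speed with $K\tau\le\frac18$, to be fixed below. For $j\ge0$ set
$$
r_j=\tfrac14+2^{-j-1},\qquad r_j'=r_j-2^{-j-3}=r_{j+1}+2^{-j-3},
$$
and
$$
f_j=\theta\,\mathbf 1_{\{|x|<r_j-Kt\}},\qquad M_j=\sup_{t\le\tau}\int f_j\,dx .
$$
We claim that $M_j\le2\cdot16^{-j}$ for all $j$, which proves the lemma. The claim holds for $j=0$. Assume that it holds for all $i\le j$.

\subsubsection*{Step 1: The far field}
We estimate $u-\cT f_j$ in the ball $\{|x|<r_j'-Kt\}$. The field $u-\cT(\theta\mathbf 1_{B_1})$ is harmonic in $B_1$ and has $L^1(B_1)$-norm at most $C(1+U)$, so it is bounded by $C(1+U)$ in $B_{3/4}$. Next,
$$
\theta\mathbf 1_{B_1}-f_j=(\theta\mathbf 1_{B_1}-f_0)+\sum_{i<j}(f_i-f_{i+1}).
$$
The first term is supported at distance at least $\frac18$ from our ball, and $f_i-f_{i+1}$ at distance at least $2^{-i-4}$. Therefore
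$$
|u-\cT f_j|\le C(1+U)+C\sum_{i<j}4^iM_i\le C_1(1+U),
$$
where $C_1$ depends neither on $j$ nor on $K$. We fix $K=4+C_1(1+U)$. Then $K\tau\le\frac18$ if $\delta_0$ is small.

\subsubsection*{Step 2: The near field}
Choose $0\le\omega\in C_c^\infty((0,2^{-j-3}))$ with $\int\omega^2=1$ and $\|\omega\|_{L^\infty}\|\omega'\|_{L^\infty}\le C4^j$, and put
$$
g=\omega(r_j'-Kt-|x|),\qquad\varphi=\int_{-\infty}^{r_j'-Kt-|x|}\omega(s)^2\,ds .
$$
Then $\partial_t\varphi=-Kg^2$, $|\nabla\varphi|=g^2$, and $\theta=f_j$ on the support of $g$. By \eqref{e:test} and Step 1,
$$
\frac{d}{dt}\int\theta\varphi\,dx\le\int g^2f_j\big(|\cT f_j|-2\big)\,dx .
$$
On the other hand, \eqref{e:comm} and $f_j^2\le f_j$ give
$$
\int g^2f_j|\cT f_j|\,dx\le\int gf_j|\cT(gf_j)|\,dx+C4^jM_j^{3/2}\le2\int g^2f_j\,dx+C4^jM_j^{3/2}.
$$
The terms which are linear in $f_j$ cancel. Since $\int\theta\varphi\,dx=0$ at $t=0$ and $\varphi=1$ for $|x|<r_{j+1}-Kt$, we obtain
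$$
M_{j+1}\le C\tau\,4^jM_j^{3/2}\le C\delta_0M_j\le M_j/16,
$$
provided $\delta_0$ is small.
\end{proof}

It remains to bound the averages of $u$ at a scale comparable with $t$.

\begin{proof}[Proof of Theorem \ref{t:finite}]
Let $(\theta,u,F)$ be a subsolution satisfying \eqref{e:frame}. Constants may depend on $\Lambda$. Fix $\tau<T$ and $r>0$, and set
$$
U=\esssup_{t<\tau}\ \sup_x\fint_{B_r(x)}|u|\,dy<\infty,\qquad N=r+\tau(1+U).
$$
By Fubini's theorem, the integral of $|u(\cdot,t)|$ over any set is at most $U$ times the measure of the $r$-neighbourhood of that set.

\subsubsection*{Step 1: The displaced mass}
Let $\vartheta=\theta-\theta_0$. We claim that
\begin{equation}\label{e:mass}
\int_{B_R(x)}|\vartheta(y,t)|\,dy\le CNR\qquad\text{for }x\in\R^2,\ R\ge r,\ t\le\tau .
\end{equation}
Let $d=\dist(\cdot,\Gamma)$ in the components where $\theta_0=0$, and $d=0$ elsewhere. Take $\varphi=\zeta\min\{1,d/r\}$, where $\zeta$ is a cutoff between $B_R(x)$ and $B_{2R}(x)$. Then
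$$
|\nabla\varphi|\le\frac CR\mathbf 1_{B_{2R}(x)}+\frac1r\mathbf 1_{B_{2R}(x)\cap\Gamma_r}\quad\text{a.e.},
$$
and \eqref{e:test} and \eqref{e:Gamma} give $\int\theta\varphi\,dy\le C\tau(1+U)R$. The same argument applies to $1-\theta$ in the components where $\theta_0=1$. Since $|\Gamma_r\cap B_R(x)|\le\Lambda rR$, the claim follows.

\subsubsection*{Step 2: The velocity}
By \eqref{e:mass} and a dyadic decomposition, the part of $\vartheta$ outside $B_{2R}(x)$ contributes to $\cT\vartheta$ in $B_R(x)$ an absolutely convergent integral, which is bounded by $CN/R$. For the remaining part we use the $L^2$ bound. Thus $\cT\vartheta$ is well defined, and
\begin{equation}\label{e:Tavg}
\fint_{B_R(x)}|\cT\vartheta|\,dy\le C\big((N/R)^{1/2}+N/R\big)\qquad\text{for }R\ge r.
\end{equation}
For a.e.\ $t$ the field $u-u_0-\cT\vartheta$ is harmonic and bounded, hence constant. By \eqref{e:frame} and \eqref{e:Tavg} it vanishes. Taking $R=r$ in \eqref{e:Tavg} and using $N\ge r$, we find
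$$
U\le\|u_0\|_{L^\infty}+C_2+C_2\frac{\tau}{r}(1+U).
$$
If $r\ge2C_2\tau$, this implies $U\le\bar U:=2\|u_0\|_{L^\infty}+2C_2+1$.

Now choose $r=\tau\max\{2C_2,(1+\bar U)/\delta_0\}$. Lemma \ref{l:local}, combined with \eqref{e:mirror} where $\theta_0=1$, applies in every ball of radius $r$ which does not meet $\Gamma$. Hence $\theta(\cdot,\tau)=\theta_0$ outside $\Gamma_r$.
\end{proof}

\section{The upper bound for periodic solutions}\label{s:channel}

In this section $(\theta,u,F)$ is a subsolution which is $2\pi$-periodic in $x_1$ and has zero vertical flux. By \eqref{e:mirror} it suffices to treat the upper edge of the mixing zone, and after a translation we may assume that $\theta_0=0$ for $x_2>0$. Repeated use of Lemma \ref{l:local} with $r=1$, together with \eqref{e:uloc}, shows that on each compact time interval $\theta$ and $F$ vanish for large $x_2$. This justifies the unbounded weights below.

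Write $y=x_2$, and let $n(y,t)$ and $J(y,t)$ be the horizontal means of $\theta$ and $F_2$, so that
\begin{equation}\label{e:1d}
\partial_tn+\partial_yJ=0.
\end{equation}
Although the flow is not one-dimensional, $J$ can be estimated in terms of $n$ alone. The computation is the one behind the IMS localization formula for Schr\"odinger operators \cite{cfks}.

\begin{lemma}\label{l:ims}
Let $H(s)=\big(2\sinh\frac s2\big)^{-2}$, and let $g\in C^1(\R)$ satisfy $|g(y)|\le Ce^{y/2}$. Then for a.e.\ $t$
$$
\int g^2(J-2n)\,dy\le-2\int g^2n^2\,dy+\iint H(y-z)\big(g(y)-g(z)\big)^2n(y)n(z)\,dy\,dz .
$$
\end{lemma}

\begin{proof}
Let $\theta_k(y)$ be the Fourier coefficients of $\theta$ in $x_1$. The coefficient with $k=0$ is $n$, and $|\theta_k|\le n$ because $\theta\ge0$. We have $\Delta u_2=2\partial_1^2\theta$, so $u_2$ is uniformly locally in $L^2$. By \eqref{e:uloc}, its coefficients for $k\ne0$ are $K_k*\theta_k$, where $K_k(s)=|k|e^{-|k||s|}$, and its mean is zero. Since \eqref{e:hull} gives $F_2\le\theta u_2+2\theta(1-\theta)$, Parseval's identity yields
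$$
J-2n\le-2n^2+\sum_{k\ne0}\Big(\operatorname{Re}\big(\overline{\theta_k}\,K_k*\theta_k\big)-2|\theta_k|^2\Big).
$$
Multiply by $g^2$, integrate, and symmetrize in the two variables of the convolution. We use
$$
\tfrac12\big(g(y)^2+g(z)^2\big)=g(y)g(z)+\tfrac12\big(g(y)-g(z)\big)^2
$$
and apply Young's inequality, with $\int K_k=2$, to the first term on the right. This gives
$$
\int g^2\operatorname{Re}\big(\overline{\theta_k}\,K_k*\theta_k\big)\le2\int g^2|\theta_k|^2+\frac12\iint K_k(y-z)\big(g(y)-g(z)\big)^2n(y)n(z).
$$
Finally, $\frac12\sum_{k\ne0}K_k=H$.
\end{proof}

For one weight the two terms on the right in Lemma \ref{l:ims} balance exactly.

\begin{lemma}\label{l:moment}
The function $t\mapsto\int n(y,t)e^{y-2t}\,dy$ is nonincreasing. In particular it is bounded by $1$.
\end{lemma}

\begin{proof}
For $g=e^{y/2}$ we have
$$
H(y-z)\big(g(y)-g(z)\big)^2=\frac{g(y)g(z)}{4\cosh^2\frac{y-z}4}\,,\qquad\int_\R\frac{ds}{4\cosh^2\frac s4}=2 .
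$$
By Young's inequality and Lemma \ref{l:ims}, $\int e^y(J-2n)\,dy\le0$. The claim follows from \eqref{e:1d}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:channel}(i)]
Fix $\tau\ge1$ and a large universal constant $K$. For $t\le\tau$ define
$$
Z_j(t)=\Big(2+\frac1\tau\Big)t+\log(K\tau)+1-2^{-j},\qquad M_j=\sup_{t\le\tau}\int_{Z_j(t)}^\infty n\,dy .
$$
We claim that $M_j\le16^{-j}(K\tau)^{-1}$. For $j=0$ this follows from Lemma \ref{l:moment}. Assume it for all $i\le j$. Choose $\omega\in C_c^\infty((2^{-j-2},2^{-j-1}))$ with $\int\omega^2=1$ and $|\omega'|^2\le C8^j$, and put
$$
g=\omega(y-Z_j(t)),\qquad\varphi=\int_{-\infty}^yg^2 .
$$
By \eqref{e:1d} and Lemma \ref{l:ims},
$$
\frac{d}{dt}\int n\varphi\,dy\le-\frac1\tau\int g^2n\,dy+\iint H(y-z)\big(g(y)-g(z)\big)^2n(y)n(z)\,dy\,dz .
$$
Since $H(s)\le s^{-2}$, the pairs with $y,z>Z_j$ contribute at most $C8^jM_j^2$ to the double integral. The other pairs contribute $2\int g^2nI\,dy$, where
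$$
I(y)=\int_{-\infty}^{Z_j}H(y-z)\,n(z)\,dz .
$$
Let $y$ lie in the support of $g$. If $z<Z_0$, then $y-z\ge\frac14$ and $H(y-z)\le Ce^{z-Z_0}$. If $Z_i<z<Z_{i+1}$ with $i<j$, then $y-z\ge2^{-i-3}$. By Lemma \ref{l:moment} and the induction hypothesis,
$$
I(y)\le Ce^{2t-Z_0}+C\sum_{i<j}4^iM_i\le\frac{C}{K\tau}\le\frac1{2\tau}
$$
for large $K$. This contribution is thus absorbed by $-\frac1\tau\int g^2n\,dy$. Since $\int n\varphi\,dy=0$ at $t=0$ and $\varphi=1$ for $y\ge Z_{j+1}$, we obtain
$$
M_{j+1}\le C\tau\,8^jM_j^2\le\frac CKM_j\le M_j/16,
$$
which proves the claim. Consequently $n(y,t)=0$ for $t\le\tau$ and $y>2t+2+\log(K\tau)$. It remains to take $\tau=\max\{1,t\}$.
\end{proof}

\section{Construction of a faster mixing zone}\label{s:plane}

In this section we prove Theorem \ref{t:fast}. We take $c=2-\eta$ and put ripples of wavelength about $\eta t$ near the edge of the zone $\{|x_2|<ct\}$. They induce velocities of order $\eta$. Very dilute droplets ride the updrafts and gain a distance of order $\eta t$, after which they reach any prescribed horizontal position at a cost of order $\eta^{3/2}t$. We choose three small parameters in the order $\eps$, $\eta$, $\mu$.

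\begin{proof}[Proof of Theorem \ref{t:fast}]\hfill

\subsubsection*{Step 1: The ripples}
Fix nonnegative functions $b\in C_c^\infty((\frac54,\frac74))$ and $\phi\in C_c^\infty((-2,-1))$ with integral $1$. For $x_2\ge0$ let
\begin{align*}
\sigma^0&=\eps\eta\,b(t)\,\phi\Big(\frac{x_2-ct}\eta\Big)\cos\frac{x_1}\eta\,,\\
G^0&=c\sigma^0e_2-\eps\eta^2\,b'(t)\,\phi\Big(\frac{x_2-ct}\eta\Big)\sin\frac{x_1}\eta\ e_1 ,
\end{align*}
and extend to $x_2<0$ with the parities of a perturbation. Then $\partial_t\sigma^0+\dv G^0=0$. Set
$$
(\sigma^r,G^r)(x,t)=\sum_{j\in\Z}(\sigma^0,G^0)(2^{-j}x,2^{-j}t).
$$
The terms have disjoint supports in time. This is a perturbation, and it vanishes for $|x_2|\le t/2$. Let $u^r=\nabla^\perp\psi^r$ be its velocity.

In the upper half-plane $\theta^c\ge\eta/8$ on the support of $(\sigma^r,G^r)$. Together with \eqref{e:ubound} this gives, for $x_2\ge0$,
$$
|\sigma^r|+|u^r|\le C\eps\eta,\qquad|\sigma^r|\le C\eps\theta^c,\qquad|G^r-c\sigma^re_2|\le C\eps\eta\,\theta^c,
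$$
with $C$ independent of $\eta$. We fix $\eps\le1$ so that $|u^r|\le\delta\eta/2$ and $(\sigma^r,G^r)$ satisfies \eqref{e:c1}.

For $1\le t\le2$, formula \eqref{e:psi} reads
$$
\psi^r=\eps\eta^2b(t)\sin\frac{x_1}\eta\int\Big(e^{-|x_2-ct-\eta s|/\eta}-e^{-|x_2+ct+\eta s|/\eta}\Big)\phi(s)\,ds .
$$
The integral is nonnegative for $x_2\ge0$. If $|x_2-2t|\le2\eta$ and $\eta$ is small, it is at least $e^{-6}-e^{-2/\eta}\ge e^{-7}$. Put $\kappa=e^{-7}\eps$. By scaling we conclude that for $0<t\le4$, $x_1\in4\pi\eta\Z$ and $x_2\ge0$,
\begin{equation}\label{e:up}
u^r_1=0,\qquad u_2^r\ge0,\qquad\text{and}\qquad u_2^r\ge\kappa\eta\,b(t)\ \text{ if }|x_2-2t|\le2\eta .
\end{equation}

\subsubsection*{Step 2: The paths}
Let $c^\sharp=2+\kappa\eta/8$ and
$$
\Sigma=\{(x,t):\ 2\le t\le4,\ ct\le x_2\le c^\sharp t\}.
$$
Given $(\bar x,\bar t)\in\Sigma$, we construct a Lipschitz path $X(t)$ with $X(\bar t)=\bar x$ and
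\begin{equation}\label{e:incl}
|\dot X-u^r(X,t)-e_2|\le1-\eta^2\qquad\text{for a.e. }t\in[t_0,100],\qquad t_0:=\eta^2 .
\end{equation}
Choose $\xi\in4\pi\eta\Z$ with $|\xi-\bar x_1|\le2\pi\eta$, and let $t_1=\bar t-\sqrt\eta\ge\frac74$. We set $X=(\xi,0)$ for $t\le t_0$ and
$$
X(t)=\Big(\xi,\ (2-\eta^2)(t-t_0)+\kappa\eta\int_0^tb\Big)\qquad\text{for }t_0\le t\le t_1 .
$$
On this interval $|X_2-2t|\le2\eta$. By \eqref{e:up}, $\dot X-u^r=(0,w_2)$ with $1\le w_2\le2-\eta^2$, so \eqref{e:incl} holds.

On $[t_1,\bar t]$ the path goes to $\bar x$ with constant velocity $(v_1,2-v_2)$. Since
$$
X_2(t_1)=2t_1+\kappa\eta+O(\eta^2),\qquad-\tfrac12\kappa\eta\le2\bar t-\bar x_2\le4\eta,
$$
for small $\eta$ we have $|v_1|\le2\pi\sqrt\eta$ and $\frac13\kappa\sqrt\eta\le v_2\le5\sqrt\eta$. Hence
$$
|\dot X-u^r-e_2|^2\le1-\tfrac23\kappa\sqrt\eta+C\eta\le(1-\eta^2)^2
$$
for small $\eta$. On $[\bar t,100]$ we take $\dot X=\frac18e_2$, for which \eqref{e:incl} is clear. Then $X_2(100)<22$. On $[100,200]$ the path descends vertically, with constant speed, to the axis $x_2=0$, where it stays. Note that $X_2\le t/4$ for $t\le\frac98t_0$ and for $t\ge99$. From now on $\eta$ is fixed.

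The field $u^r$ is uniformly continuous on $\R^2\times[t_0/2,201]$, and \eqref{e:incl} is a convex condition on $\dot X$. We can therefore choose $0<\ell<t_0/16$ and then mollify $X$ in time so that the following holds. The path is smooth with $X_2\ge0$, it rests on the axis for $t\le t_0/2$ and for $t\ge201$, it satisfies $|X(\bar t)-\bar x|<\ell$, and
\begin{equation}\label{e:incl2}
|\dot X(t)-u^r(x,t)-e_2|\le1-\tfrac12\eta^2\qquad\text{if }|x-X(t)|<\ell,\ \ x_2>\tfrac t2,\ \ t\ge\tfrac{t_0}2 .
\end{equation}

\subsubsection*{Step 3: The droplets}
Let $\zeta\ge0$ be smooth and radial with $\{\zeta>0\}=B_\ell(0)$. A light droplet along $X$ and a heavy one along $X^*$ are described by
\begin{align*}
\sigma^X&=\zeta(x-X(t))-\zeta(x-X^*(t)),\\
G^X&=\zeta(x-X(t))\dot X(t)-\zeta(x-X^*(t))\dot X^*(t).
\end{align*}
This pair solves $\partial_t\sigma^X+\dv G^X=0$, has the required parities, and vanishes for $|x_2|>3t$ and for $t\notin[t_0/2,201]$. In $\{x_2>t/2\}$ only the light droplet is present, and $\sigma^X>0$ near $(\bar x,\bar t)$.

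For $t\le256$ the field $u^r$ has the period $P=256\pi\eta$ in $x_1$. By compactness, finitely many of the sets $\{\sigma^X>0\}$ cover $\Sigma\cap\{0\le x_1\le P\}$. Let $(\sigma^d,G^d)$ be the sum of the corresponding pairs, of their translates by $P\Z e_1$, and of all rescalings of these by $(x,t)\mapsto(2^{-j}x,2^{-j}t)$, $j\in\Z$. At each time a bounded number of scales contributes. Hence $(\sigma^d,G^d)$ is a perturbation, and by \eqref{e:ubound} its velocity $u^d$ is bounded. Since $u^r$ is invariant under the same rescalings, every droplet satisfies \eqref{e:incl2}. By convexity, in $\{x_2>t/2\}$ we have
\begin{equation}\label{e:incl3}
\sigma^d\ge0,\qquad G^d=\sigma^dV,\qquad|V-u^r-e_2|\le1-\tfrac12\eta^2
\end{equation}
for a suitable $V$. Moreover $\sigma^d>0$ on $\{ct\le x_2\le c^\sharp t\}$.

\subsubsection*{Step 4: Conclusion}
We apply Theorem \ref{t:crit} to $(\sigma,G)=(\sigma^r,G^r)+\mu(\sigma^d,G^d)$ with $\mu>0$ small. Its velocity $u=u^r+\mu u^d$ satisfies $|u|\le\delta\eta$. For $0\le x_2\le t/2$ we take $\sigma''=0$, and \eqref{e:c1} holds because $\theta^c\ge\frac14$ and $(\sigma,G)=O(\mu)$ there. For $x_2>t/2$ we take $(\sigma',G')=(\sigma^r,G^r)$ and $\sigma''=\mu\sigma^d$. Then \eqref{e:c1} holds by Step 1, and \eqref{e:c2} follows from \eqref{e:incl3} for small $\mu$.

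We obtain a strict subsolution with $0<\theta<1$ on $\{t>0,\ |x_2|\le c^\sharp t\}$. Its density is continuous, invariant under $(x,t)\mapsto(2x,2t)$ and periodic in $x_1$ for $2\le t\le4$. It is therefore bounded away from $0$ and $1$ on this set. Theorem \ref{t:ci} completes the proof.
\end{proof}

\begin{remark}
On every bounded time interval this subsolution is periodic in $x_1$. By scaling, the rate $c^\sharp$ is therefore also attained by solutions of any given period during an initial time interval.
\end{remark}

\section{Construction of the logarithmic excess}\label{s:jet}

For a fixed period the ripples would have to follow a front which moves away from $x_2=2t$. We use instead a dilute jet with pointed tips, whose density decays like $1/t$ as it is stretched. The jet induces an upward velocity of order $1/t$ at its own tips, and this integrates to a logarithm.

\begin{proof}[Proof of Theorem \ref{t:channel}(ii)]\hfill

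\subsubsection*{Step 1: The profile}
Let $L(y)=\min\{\max\{-y,0\},2\pi\}$ and
$$
S(x_1,y)=\sum_{k\in\Z}\big(L(y)-|x_1-2\pi k|\big)_+ .
$$
Then $S$ is Lipschitz, $0\le S\le L(y)$, $S>0$ for $y<-\pi$, and $S=2\pi$ for $y\le-2\pi$. Define
$$
Q(x_1,y)=\begin{cases}\displaystyle\frac13\sum_{k\in\Z}\big(L(y)-|x_1-2\pi k|\big)_+\,(x_1-2\pi k,\ y)&y\ge-2\pi,\\[8pt]
2\pi\big(y+\tfrac43\pi\big)e_2&y\le-2\pi.\end{cases}
$$
The two expressions agree for $y=-2\pi$. In the first one each scalar factor is homogeneous of degree one about the point $(2\pi k,0)$. Hence $\dv Q=S$. Moreover $Q=Sq$, where
\begin{equation}\label{e:q}
|q_1|\le\pi,\qquad y\le q_2\le y/3\qquad\text{on }\{S>0\}.
\end{equation}

Let $v$ be the velocity of $S$. It is continuous, and $|v|\le Ce^{-|y|}$ because $S$ depends on $x_1$ only for $-2\pi<y<0$. For $k\ne0$ the Fourier coefficients of $S$ are
$$
S_k(y)=\frac{2}{\pi k^2}\sin^2\frac{kL(y)}2\ge0 .
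$$
By \eqref{e:psi}, the vertical velocity at the tips is positive:
$$
4v_0:=v_2(0,0)=\sum_{k\ne0}|k|\int e^{-|k||y|}S_k(y)\,dy>0 .
$$
Fix $d_0>0$ such that $v_2\ge3v_0$ on $\{S>0,\ y\ge-d_0\}$.

\subsubsection*{Step 2: The jet}
We choose first $\alpha>0$ small and then $t_0\ge64$ large. Let $\gamma_0=\alpha v_0\le\frac14$. Let $0\le\omega\le1$ be smooth, with $\omega=0$ on $(-\infty,1]$ and $\omega=1$ on $[\frac98,\infty)$, and set
$$
A(t)=\frac\alpha t\,\omega\Big(\frac t{t_0}\Big),\qquad Z(t)=2t-\frac{15}8t_0+\gamma_0\log\frac t{t_0}\,.
$$
For $t\ge t_0$ we have $2\pi+1<t_0/8\le Z\le\frac94t$. Moreover $Z\le t/2$ for $t_0\le t\le\frac98t_0$.

Put $(\sigma,G)=0$ for $t\le t_0$. For $t\ge t_0$ and $x_2\ge1$ define
$$
\sigma=A\,S(x_1,x_2-Z),\qquad G=\dot Z\sigma e_2-\dot A\,Q(x_1,x_2-Z).
$$
On the line $x_2=1$ this gives $\sigma=2\pi A$ and $G=j(t)e_2$ for some function $j$. For $0\le x_2\le1$ let
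$$
\sigma=2\pi A\,x_2,\qquad G=\big(j+\pi\dot A\,(1-x_2^2)\big)e_2 ,
$$
and extend to $x_2<0$ with the required parities. Then $(\sigma,G)$ is a $2\pi$-periodic perturbation. Since $|\dot A|\le C\alpha/t^2$, it satisfies, together with its velocity $u$,
\begin{equation}\label{e:small}
|\sigma|+|G|+|u|\le C\alpha/t .
\end{equation}
The velocity is the sum of $A\,v(x_1,x_2-Z)$ and its mirror image. Hence
\begin{equation}\label{e:ujet}
u=A\big(v(x_1,x_2-Z)+O(e^{-t_0/8})\big)\qquad\text{for }x_2\ge0 .
\end{equation}

\subsubsection*{Step 3: Verification of the criterion}
We apply Theorem \ref{t:crit} with $c=1$. For $0\le x_2\le t/2$ we take $\sigma''=0$, and for $x_2>t/2$ we take $(\sigma',G')=0$. By \eqref{e:small} all the smallness conditions hold for large $t_0$. It remains to show that
$$
w=\frac{V-u}{1-\sigma}\in D,\qquad\text{that is,}\qquad w_1^2<w_2(2-w_2),
$$
at points with $x_2>t/2$ and $\sigma>0$, where $V=G/\sigma$. At such a point $t>\frac98t_0$, so that $A=\alpha/t$ and
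$$
V=\Big(2+\frac{\gamma_0}t\Big)e_2+\frac qt\,.
$$
The depth $d=Z-x_2$ satisfies $0<d\le\frac74t$. Thus \eqref{e:q} and \eqref{e:small} give, for large $t_0$,
\begin{equation}\label{e:w}
|w_1|\le C/t,\qquad w_2\ge\tfrac18 .
\end{equation}
Since $\sigma\le\alpha d/t$, we also have
$$
t(1-\sigma)(2-w_2)=t(2-2\sigma-V_2+u_2)\ge\Big(\frac13-2\alpha\Big)d-\alpha v_0+tu_2 .
$$
If $d\le d_0$, then $tu_2\ge2\alpha v_0$ by \eqref{e:ujet}, for large $t_0$. If $d\ge d_0$, then $tu_2\ge-C\alpha$, and the first term on the right dominates once $\alpha$ is small in terms of $d_0$. In both cases $2-w_2\ge\alpha v_0/t$. Together with \eqref{e:w} this yields
$$
w_2(2-w_2)\ge\frac{\alpha v_0}{8t}>\frac{C^2}{t^2}\ge w_1^2
$$
for $t\ge t_0$, provided $t_0$ is large.

We obtain a $2\pi$-periodic strict subsolution whose mixing zone contains $\{|x_2|<Z(t)-\pi\}$ for $t>\frac98t_0$. For $\gamma=\gamma_0/2$ and large $t$ we have $Z(t)-\pi>2t+\gamma\log t$. The result follows from Theorem \ref{t:ci}.
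\end{proof}

\end{document}
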